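\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ball}{\mathbb{B}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Surface Tension of Minimal Matchings]{Surface Tension and Second-Order Asymptotics of Random Euclidean Minimal Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the effect of the boundary on the minimal Euclidean matching of $n$ independent uniform points in a Lipschitz domain $\Omega\subseteq\R^d$ of unit volume. In every dimension $d\ge 2$, we prove that its expected length is
\begin{equation*}
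\beta n^{1-1/d}+\sigma\,\mathcal H^{d-1}(\partial\Omega)\,n^{1-2/d}+o(n^{1-2/d}),
\end{equation*}
where $\beta$ is the Beardwood--Halton--Hammersley constant of the problem and $\sigma>0$ depends only on $d$. On the flat torus the second term is absent. The main step shows that two minimal matchings of the same Poisson points, with different boundary conditions, can be joined at a negligible cost per unit area.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
This paper determines the second term in one of the classical limit theorems of geometric probability. For a finite set $Y\subseteq\R^d$ of even cardinality, let
\begin{equation*}
L(Y)=\min\Big\{\sum_{\{x,y\}\in M}|x-y| \;\Big|\; M\text{ is a partition of }Y\text{ into pairs}\Big\},
\end{equation*}
and let $L_n$ be the value of $L$ on $n$ independent uniform points in a domain of unit volume.

Beardwood, Halton, and Hammersley \cite{BHH} showed that the shortest tour through such points has length asymptotic to a constant times $n^{1-1/d}$. The corresponding law $L_n\sim\beta n^{1-1/d}$ for matchings is contained in the work of Papadimitriou \cite{Pa}, Steele \cite{St}, and Rhee \cite{Rh93}. Error bounds were found by Alexander \cite{Al} and Redmond and Yukich \cite{RY}; see also the book \cite{Yu}. For matchings in the cube, Koo and Lee \cite{KL} give
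\begin{equation}\label{E:known}
-Cn^{\frac{d-2}{2(d-1)}}\le \E L_n-\beta n^{1-1/d}\le Cn^{1-2/d}.
\end{equation}
Positive lower bounds on corrections of this kind go back to Rhee's study of planar tours \cite{Rh94}.

The order $n^{1-2/d}$ is what one obtains if each point next to the boundary pays an extra amount comparable to the spacing between points. This suggests that the correction is asymptotic to a universal constant times the surface area. Numerical studies use periodic boundary conditions to remove it \cite{BM}. To our knowledge, it has remained open in every dimension $d\geq 2$ whether the normalized correction converges. In the plane, the question is simply whether $\E L_n-\beta\sqrt n$ has a limit. We prove that the normalized correction converges and that the limit is a positive multiple of the surface area.

The difficulty is that cutting a matching along a hypersurface, as in the proofs of \eqref{E:known}, costs as much as the term we want to identify. A priori, different domains could also select different optimal patterns in the bulk, separated by interfaces of positive cost. The correction would then be nonlocal and might oscillate.

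We exclude this by studying the alternating paths along which two minimal matchings differ. The idea of superimposing two ground states and flipping portions of their domain walls is due to Newman and Stein \cite{NS01}, in the setting of planar spin glasses. Krishnan and Ray \cite{KR} used this approach to prove uniqueness for the disordered monomer-dimer model on $\mathbb Z^d$, by an argument that relies on the presence of monomers. Our argument applies to perfect matchings and takes place in finite volume. It plays a square function inequality along each path against the randomness in the position of a single vertex.

Two other ideas are borrowed. We compute the surface tension on flat cylinders whose width and height tend to infinity separately, as is done for phase transitions by Alberti and Bellettini \cite{AB} and, in stationary media, by Morfe \cite{Mo}. To repair parity defects, we adapt the gauge symmetry argument that bounds interface energies in spin glasses, due to Aizenman and Fisher and to Newman and Stein (see \cite{NS92}).

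\subsection{Assumptions}
Throughout, $d\ge2$ and $\Omega\subseteq\R^d$ is a bounded, connected, open set with Lipschitz boundary. We write $|\Omega|$ for its volume and $\Per(\Omega)=\mathcal H^{d-1}(\partial\Omega)$. The sample size $n$ is even.

We let $X$ be a Poisson process of unit intensity in $\R^d$. Each bounded open set $A$ that we consider is given an independent uniform point $z_A\in A$, called its \emph{spare point}. We set $X[A]=X\cap A$ if this set has even cardinality, and $X[A]=(X\cap A)\cup\{z_A\}$ otherwise.

\subsection{Main results}

\begin{theorem}\label{T:main}
There is a constant $\sigma>0$ depending only on $d$ such that, whenever $|\Omega|=1$,
\begin{equation*}
\E L_n=\beta n^{1-1/d}+\sigma\Per(\Omega)\,n^{1-2/d}+o(n^{1-2/d}).
\end{equation*}
If $d\ge3$, then $n^{2/d-1}(L_n-\beta n^{1-1/d})\to\sigma\Per(\Omega)$ in $L^2$. Both statements hold on the flat torus $\R^d/\mathbb Z^d$, with $\Per(\Omega)$ replaced by zero.
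\end{theorem}

For example, $\E L_n-\beta\sqrt n\to4\sigma$ in the unit square. We deduce Theorem \ref{T:main} from its Poisson version.

\begin{theorem}\label{T:poisson}
With the same constants, as $R\to\infty$,
\begin{equation*}
\E L(X[R\Omega])=\beta|\Omega|R^d+\sigma\Per(\Omega)R^{d-1}+o(R^{d-1}).
\end{equation*}
For a cube of side $R$ with the periodic metric, the expectation is $\beta R^d+o(R^{d-1})$.
\end{theorem}

The next result is the reason that the correction is local. Let $M$ and $M'$ be the minimal matchings of $X[A]$ and $X[A']$. Either of $A,A'$ may be a cube with the periodic metric. Let $Q_T=(-T/2,T/2)^{d-1}$, and suppose that, in some orthonormal coordinates, the cylinder $B=Q_T\times(0,h)$ lies in $A\cap A'$. The edges that belong to exactly one of $M,M'$ form a graph with degrees at most two. Its part inside $B$ consists of loops and \emph{arcs}, each arc ending on $\partial B$ or at a spare point. (Intersections between the interiors of edges are ignored.) Let $\nu(B)$ be the number of arcs joining the bottom of $B$ to its top.

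\begin{theorem}\label{T:crossing}
There is a nonincreasing function $\theta$, depending only on $d$, such that $\lim_{h\to\infty}\theta(h)=0$ and
\begin{equation*}
\E\nu(B)\le\theta(h)\,T^{d-1}\quad\text{if }T\ge h\ge1.
\end{equation*}
\end{theorem}

Thus $M$ and $M'$ can be exchanged across a thick layer while creating few unmatched points per unit area. The proof uses the freedom to flip alternating paths one at a time, and we make no claim about the traveling salesman problem.

\subsection{Organization of the paper}
Section \ref{S:notation} fixes notation, and Theorem \ref{T:crossing} is proved in Section \ref{S:paths}. Section \ref{S:finite} introduces a finite-volume surface tension and compares it with the matching in $R\Omega$. Theorem \ref{T:poisson} is proved in Section \ref{S:infinite} and Theorem \ref{T:main} in Section \ref{S:binomial}. Appendix \ref{A:parity} contains two estimates based on parity. The standard probabilistic tools we use are stated in Appendix \ref{A:tools}.

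\section{Notations}\label{S:notation}

\subsection{General}
Constants $c,C>0$ depend only on $d$, and $c_\Omega,C_\Omega$ depend also on $\Omega$. The ball with center $x$ and radius $r$ is $\Ball(x,r)$, and $\#S$ is the cardinality of $S$. A finite set is \emph{even} if its cardinality is even. The sum of finite sets means their symmetric difference.

\subsection{Chains}
A \emph{chain} $Z$ is a finite sum of segments with coefficients modulo two. Its length is $\|Z\|$, and its boundary $\partial Z$ is the sum of the pairs of endpoints. A chain decomposes into cycles and paths that pair the points of $\partial Z$. Hence
\begin{equation}\label{E:chains}
L(Y)=\min\{\|Z\|\mid\partial Z=Y\},\qquad |L(Y+S)-L(Y)|\le L(S).
\end{equation}
The same holds on a torus. We regard matchings as chains, and write $Z|_U$ for the restriction of $Z$ to a polyhedral open set $U$.

Almost surely, our matchings are in general position with respect to any given such $U$. In particular, if $M$ matches $Y$, then $\partial(M|_U)=(Y\cap U)+(M\cap\partial U)$. Distinct matchings of the same subset of our random points almost surely have distinct lengths. Indeed, the difference depends on some point $x$ through $\operatorname{dist}(x,u)-\operatorname{dist}(x,v)$ with $u\ne v$, and the level sets of this function are null.

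\subsection{The two matchings}
In Sections \ref{S:finite} and \ref{S:infinite} and Appendix \ref{A:parity}, $Y=X[R\Omega]$ with $R\geq 1$, and $M$ is its minimal matching.

We compare $M$ with a stationary matching. Let $O$ be an independent, uniformly random orthogonal matrix, let $N\ge 1$, and put $A_N=O(-N/2,N/2)^d$ and $Y_0=X[A_N]$. Let $L_0$ be the matching functional for the periodic metric on $A_N$, and let $M_0$ be the corresponding minimal matching of $Y_0$. We extend $Y_0$ and $M_0$ periodically to $\R^d$. The law of the extended pair is invariant under all isometries. In particular,
\begin{equation}\label{E:stationary}
\E\|M_0|_U\|=\beta_N|U|,\qquad\text{where }\beta_N=N^{-d}\,\E L_0(Y_0).
\end{equation}

\section{Alternating Paths}\label{S:paths}

\subsection{Long edges}
We begin with a deterministic exchange argument.

\begin{lemma}\label{L:long}
There is a constant $C_0$ such that at most $C_0$ edges of a minimal matching have length at least $20r$ and meet a given ball of radius $r$. This holds also for the periodic extension of a minimal matching on a cubic torus.
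\end{lemma}

\begin{proof}
Each such edge contains a segment of length $10r$ that starts in the ball. Suppose two of these segments, from different edges, have unit directions at distance less than one. Delete both, join their initial points, and join their terminal points. The boundary is unchanged, a length $20r$ is removed, and at most $2r+12r$ is added. This contradicts \eqref{E:chains}, so the directions are $1$-separated and their number is bounded.

On a torus of side $N$, edges have length at most $\sqrt d\,N$. We may then assume $20r\le\sqrt d\,N$, so only boundedly many translates of one edge meet the ball.
\end{proof}

An edge shorter than $20$ that meets $\Ball(x,1)$ has its endpoints in $\Ball(x,21)$. For all of our random matchings, it follows that
\begin{equation}\label{E:unit}
\E\,\#\{\text{edges meeting }\Ball(x,1)\}\le C\quad\text{for every }x\in\R^d.
\end{equation}
In particular, $\beta_N\le C$.

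\subsection{Crossings of a cylinder}
If $Z$ is made of pieces of edges of $M+M'$, its \emph{signed length} $w(Z)$ is the length of its part in $M$ minus the length of its part in $M'$. Thus
\begin{equation}\label{E:flip}
\|M+Z\|\le\|M\|-w(Z),\qquad\|M'+Z\|\le\|M'\|+w(Z).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:crossing}]
Write $\nu=\nu(B)$. By \eqref{E:unit}, $\E\nu\le CT^{d-1}$. Below, $\gamma$ ranges over the $\nu$ crossing arcs, oriented from bottom to top. For $0<t<h$, let $p_\gamma(t)$ be the first point of $\gamma$ at height $t$, and let $s_\gamma(t)$ be the signed length of $\gamma$ up to $p_\gamma(t)$.

\textbf{Step 1:} signed lengths are bounded on average

We claim that
\begin{equation}\label{E:bounded}
\sum_\gamma|s_\gamma(t')-s_\gamma(t)|\le C(T^{d-1}+\nu)\quad\text{if }0<t<t'<h.
\end{equation}
Let $Z$ be the sum of the subarcs from $p_\gamma(t)$ to $p_\gamma(t')$ over those $\gamma$ with $s_\gamma(t')>s_\gamma(t)$. The set $\partial Z$ has at most $2\nu$ points and lies in $Q_T\times\{t,t'\}$. Since $h\le T\le T^{d-1}$, a single polygonal curve of length $CT^{d-1}$ passes within distance $C$ of every point of these two sections. Moving the points of $\partial Z$ to the curve and pairing them consecutively gives $L(\partial Z)\le C(T^{d-1}+\nu)$.

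By \eqref{E:chains}, \eqref{E:flip}, and the minimality of $M$, we have $w(Z)\le L(\partial Z)$. The negative differences are bounded in the same way using $M'$. This proves \eqref{E:bounded}.

\textbf{Step 2:} differences of averages are rarely small

Fix $r\ge20$, $\delta\in(0,1)$, and $J\in\mathbb N$, and assume $h\ge3r(2^J+1)$. Put $t_j=3rj$. Let $I$ be a dyadic subinterval of $\{1,\dots,2^J\}$ with $\#I\ge2$. Denote its lower and upper halves by $I^-$ and $I^+$, and define
\begin{equation*}
\Delta_\gamma(I)=\frac{2}{\#I}\Big(\sum_{j\in I^+}s_\gamma(t_j)-\sum_{j\in I^-}s_\gamma(t_j)\Big).
\end{equation*}
We claim that
\begin{equation}\label{E:anti}
\E\,\#\{\gamma\mid|\Delta_\gamma(I)|\le\delta\}\le\big(Cr^{1-d}+\kappa_r(\delta)\big)T^{d-1},
\end{equation}
where $\kappa_r(\delta)$ depends only on $d,r,\delta$ and tends to zero with $\delta$.

Let $i=\max I^-$ and $B'=Q_T\times[t_i,t_{i+1}]$. Discard every arc that uses an edge longer than $r$ meeting $B'$. The slab $B'$ is covered by $C(T/r)^{d-1}$ balls of radius $r/20$, and each edge belongs to at most one arc because $B$ is convex. By Lemma \ref{L:long}, at most $C(T/r)^{d-1}$ arcs are discarded.

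For a remaining arc $\gamma$, let $x$ be the terminal vertex of the edge containing $p_\gamma(t_i+r)$. Let $u$ be the partner of $x$ in $M$ and $v\neq u$ its partner in $M'$. Both edges at $x$ have length at most $r$ and lie in $B'$. The points $x,u,v$ have degree two in $M+M'$, so they belong to $X$. Along $\gamma$, the point $p_\gamma(t_j)$ comes before these two edges if $j\le i$, and after them if $j>i$. Consequently,
\begin{equation}\label{E:onevertex}
\Delta_\gamma(I)=|x-u|-|x-v|+a,
\end{equation}
where $a$ is determined by the two parts of $\gamma$ that remain when the edges at $x$ are deleted.

We count such $x$ by the Mecke formula. That is, we fix $X$ and the spare points, add a point $x\in B'$ to $X$, and integrate over $x$. The two sets to be matched are then $W\cup\{x\}$ and $W'\cup\{x\}$, where $W$ and $W'$ do not depend on $x$. If the partners of $x$ are $u$ and $v$, the other edges must form the minimal matchings of $W\setminus\{u\}$ and $W'\setminus\{v\}$. Hence the number $a$ in \eqref{E:onevertex} is a function of $(u,v)$ and does not otherwise depend on $x$.

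For a given pair $(u,v)$, the points $x$ to be counted therefore have volume at most $q(v-u)$, where
\begin{equation*}
q(y)=\sup_{a\in\R}\Big|\Big\{x\in\Ball(0,r)\;\Big|\;\big||x|-|x-y|+a\big|\le\delta\Big\}\Big|.
\end{equation*}
Sum over distinct $u,v\in X\cap B'$ with $|u-v|\le2r$. By the Mecke formula again, the expectation of the sum is at most
\begin{equation*}
3rT^{d-1}\int_{\Ball(0,2r)}q(y)\,dy=:\kappa_r(\delta)T^{d-1}.
\end{equation*}
For $y\ne0$, the image of Lebesgue measure on $\Ball(0,r)$ under $x\mapsto|x|-|x-y|$ has no atoms. Thus $q(y)\to0$ as $\delta\to0$, and \eqref{E:anti} follows by dominated convergence.

\textbf{Step 3:} the square function

Fix the configuration and an arc $\gamma$. Give $\{1,\dots,2^J\}$ the uniform probability measure, and consider the dyadic martingale with terminal value $j\mapsto s_\gamma(t_j)-s_\gamma(t_1)$. Let $b_\gamma$ be the $L^1$ norm of this terminal value. The increments at $j$ are $\pm\frac12\Delta_\gamma(I)$, where $I$ runs over the $J$ dyadic intervals containing $j$ with $\#I\geq2$. The mean fraction of increments of size at most $\delta/2$ is
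\begin{equation*}
g_\gamma=\sum_I\frac{\#I}{J2^J}\,\mathbf 1\{|\Delta_\gamma(I)|\le\delta\}.
\end{equation*}
Outside a set of $j$ of measure at most $2g_\gamma$, more than half of the increments exceed $\delta/2$ in size, so the square function exceeds $\delta\sqrt{J/8}$. Burkholder's inequality gives
\begin{equation*}
1\le2g_\gamma+\frac{Cb_\gamma}{\delta\sqrt J}.
\end{equation*}

Now sum over $\gamma$ and take expectations. By \eqref{E:bounded}, $\sum_\gamma b_\gamma\le C(T^{d-1}+\nu)$. The weights in $g_\gamma$ add up to one, so \eqref{E:anti} bounds $\E\sum_\gamma g_\gamma$. If $\delta\sqrt J$ is large enough, we can absorb the term containing $\E\nu$ and obtain
\begin{equation*}
\E\nu\le C\Big(r^{1-d}+\kappa_r(\delta)+\frac1{\delta\sqrt J}\Big)T^{d-1}.
\end{equation*}
Choosing $r$, then $\delta$, then $J$ makes the bracket as small as we please. The estimate holds for every $h\ge3r(2^J+1)$, which proves the theorem.
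\end{proof}

\section{Finite-Volume Surface Tension}\label{S:finite}

In this section we fix parameters $K\ge1$ and $T\ge h\ge2d$.

\subsection{The cell problem}
We think of the bottom of a cylinder as a wall. On its top we prescribe the trace of $M_0$, allowing exceptions at the price $K$ each.

\begin{definition}
Let $B$ be a cylinder congruent to $Q_T\times(0,h)$, with top face $F$. Set
\begin{equation*}
\Phi(B)=\inf_S\Big\{L\big((Y_0\cap B)+(M_0\cap F)+S\big)+K\#S\Big\}-\|M_0|_B\|,
\end{equation*}
where $S$ ranges over the finite subsets of $\overline F$ for which the argument of $L$ is even. The finite-volume surface tension is $\sigma_N=\sigma_N(K,h,T)=T^{1-d}\,\E\Phi(B)$.
\end{definition}

By \eqref{E:chains}, the infimum can be restricted to a countable family, so $\Phi(B)$ is measurable. By invariance, $\sigma_N$ does not depend on the position of $B$. Joining the points of $M_0\cap(\partial B\setminus F)$ vertically to $\overline F$ shows that
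\begin{equation*}
-\|M_0|_B\|\le\Phi(B)\le(K+h)\,\#(M_0\cap\partial B).
\end{equation*}
In view of \eqref{E:unit}, $\sigma_N$ is bounded uniformly in $N$.

The following estimate justifies charging a fixed price for each exception. This is not obvious in the plane, where pairing a few points along a curve may cost a fixed fraction of its length. The proof is in Appendix \ref{A:parity}.

\begin{prop}\label{P:parity}
Let $\Gamma$ be a connected set that lies within distance one of $R\Omega$ and can be covered by $m$ unit balls. It may depend on $O$ and the spare points, but not on $X$. Let
\begin{equation*}
\Xi=\sup_S\{L(Y)-L(Y+S)-K\#S\},
\end{equation*}
where $S$ ranges over all even sets within distance $d$ of $\Gamma$. If $K\ge C_\Omega$, then $\E\Xi\le C_\Omega mK^{-1/2}$. If $R\Omega\subseteq A_N$, the same bound holds for the variable $\Xi_0$ defined with $L_0,Y_0$ in place of $L,Y$.
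\end{prop}

\subsection{Covering the boundary}

\begin{lemma}\label{L:cover}
For large $R$ there are cylinders $B_1,\dots,B_k$, each equal to $Q_T\times(0,h)$ in its own orthonormal coordinates, with the following properties:
\begin{itemize}
\item[(i)] In the coordinates of $B_i$ and inside $\Ball(0,30dT)$, we have $\{x_d>1/T\}\subseteq R\Omega\subseteq\{x_d>0\}$.
\item[(ii)] The prolonged cylinders $Q_T\times(-d,h+1)$ are pairwise disjoint.
\item[(iii)] $kT^{d-1}=(\Per(\Omega)+o(1))R^{d-1}$ as $R\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Up to a set of arbitrarily small area, $\partial\Omega$ is a finite union of disjoint compact pieces of Lipschitz graphs, each lying over a finite union of cubes. Fix $\Lambda$ much larger than $T$, and divide the base of each graph $g$ into cubes of side $\Lambda/R$. By the theorems of Rademacher, Egorov, and Lusin, $g$ is uniformly differentiable, with continuous gradient, on a compact set of almost full measure. In each small cube that meets this set, choose a point of the set and take the tangent plane there.

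Now dilate by $R$. If $R$ is large, the graph stays closer than $1/(2T)$ to the chosen plane over the $40dT$-neighborhood of the base cube. Tile the plane by copies of $Q_T$. Keep the tiles whose projections lie in the base cube, at distance at least $10dT$ from its boundary. This loses a fraction at most $C_\Omega T/\Lambda$ of the area above the cube. Move the tiles outward by $1/(2T)$ and use them as the bottoms of the cylinders.

Properties (i) and (ii) hold by construction. Each cylinder contains a part of $R\partial\Omega$ of area at least $T^{d-1}$, so $kT^{d-1}\le\Per(\Omega)R^{d-1}$. All the losses can be made arbitrarily small, and (iii) follows by a diagonal argument.
\end{proof}

Let $F_i$ be the top of $B_i$, and let $\hat B_i=Q_T\times(-d,h)$ in the coordinates of $B_i$. Take the interior of the union of the closed unit lattice cubes meeting $R\Omega$, remove the closures of all the $\hat B_i$, and call the result $U$. The polyhedral set
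\begin{equation*}
P=U\cup B_1\cup\dots\cup B_k
\end{equation*}
contains $R\Omega$ up to a null set, and each $F_i$ lies in $\partial U$. Let $\Sigma$ be the union of $\partial U\setminus\bigcup_iF_i$ and the lateral faces of the $\hat B_i$.

For large $R$, the set $\Sigma\cup(U\setminus R\Omega)$ can be covered by $C_\Omega(h/T)R^{d-1}$ unit balls. Indeed, the $2d$-neighborhood of the lateral faces needs $CkhT^{d-2}$ balls. Any other point $x$ of this set lies outside all the $\hat B_i$ and within $\sqrt d$ of $R\partial\Omega$. Then $\Ball(x,\sqrt d+1)$ contains a part of $R\partial\Omega$ of area at least $c_\Omega$, and by (i) this part misses the cylinders. By (iii), the area of $R\partial\Omega$ outside the cylinders is $o(R^{d-1})$, so these points need only $o(R^{d-1})$ balls.

Moreover, $|B_i\setminus R\Omega|\le T^{d-2}$, and a unit ball meets boundedly many of our faces. If $P\subseteq A_N$, we conclude from \eqref{E:unit} that
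\begin{equation}\label{E:errors}
|P\setminus R\Omega|+\E\#\big((Y+Y_0)\cap P\big)+\E\#\big((M\cup M_0)\cap\Sigma\big)\le C_\Omega\frac hT R^{d-1}.
\end{equation}

We apply Proposition \ref{P:parity} to the following set $\Gamma$. It consists of $R\partial\Omega$, the boundaries $\partial B_i$, curves in $R\overline\Omega$ that connect the components of $R\partial\Omega$, and a shortest segment to $R\partial\Omega$ from each spare point lying in $R\Omega$. The added curves have length at most $C_\Omega R$, so $m\le C_\Omega R^{d-1}$. For $K\ge C_\Omega$, this gives
\begin{equation}\label{E:xi}
\E\Xi+\E\Xi_0\le C_\Omega K^{-1/2}R^{d-1}.
\end{equation}
The faces $\overline{F_i}$, the set $\Sigma$, and the set $(Y+Y_0)\cap P$ all lie within distance $d$ of $\Gamma$.

\subsection{Comparison with the cell problem}
Define
\begin{equation*}
\mathcal E=\mathcal E(K,h,T)=K^{-1/2}+K\theta(h-1)+(K+h)\frac hT.
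\end{equation*}

\begin{prop}\label{P:compare}
Let $K\ge C_\Omega$. There is an $R_0=R_0(\Omega,K,h,T)$ such that, if $R\ge R_0$ and $N$ is so large that $\overline P\subseteq A_N$ almost surely, then
\begin{equation*}
\big|\E L(Y)-\beta_N|\Omega|R^d-\sigma_N\Per(\Omega)R^{d-1}\big|\le C_\Omega\mathcal ER^{d-1}.
\end{equation*}
\end{prop}

\begin{proof}
Put $\Psi=\|M_0|_P\|+\sum_i\Phi(B_i)$. By \eqref{E:stationary}, $\E\Psi=\beta_N|P|+\sigma_NkT^{d-1}$. Both $\beta_N$ and $\sigma_N$ are bounded uniformly in $N$. By Lemma \ref{L:cover}(iii) and \eqref{E:errors}, it therefore suffices to prove that $|\E L(Y)-\E\Psi|\le C_\Omega\mathcal ER^{d-1}$.

\textbf{Step 1:} upper bound

For each $i$, take an admissible set $S_i\subseteq\overline{F_i}$ and a shortest chain $Z_i$ with boundary $(Y_0\cap B_i)+(M_0\cap F_i)+S_i$. In the chain $Z=M_0|_U+\sum_iZ_i$, the points of $M_0\cap F_i$ cancel. Thus $\partial Z=Y+\sum_iS_i+S'$, where
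\begin{equation*}
S'=\big((Y+Y_0)\cap P\big)+\Big(M_0\cap\partial U\setminus\bigcup_iF_i\Big).
\end{equation*}
By the definition of $\Xi$,
\begin{equation*}
L(Y)\le\|M_0|_U\|+\sum_i\big(\|Z_i\|+K\#S_i\big)+K\#S'+\Xi.
\end{equation*}
Taking the infimum over the $S_i$ gives $L(Y)\le\Psi+K\#S'+\Xi$. The upper bound follows from \eqref{E:errors} and \eqref{E:xi}.

\textbf{Step 2:} exchanging the two matchings

Let $B_i'=Q_T\times(1/T,h)\subseteq B_i$. This cylinder lies in $R\Omega\cap A_N$. Among the arcs of $M+M_0$ in $B_i'$, let $H_i$ be the sum of those with both ends on $F_i$. Let $S_i$ now denote the set of endpoints on $F_i$ of the other arcs. Then
\begin{equation}\label{E:Hi}
\partial H_i=(M\cap F_i)+(M_0\cap F_i)+S_i.
\end{equation}
An arc starting in $S_i$ ends on the bottom of $B_i'$, on a lateral face, or at a spare point. By Theorem \ref{T:crossing}, applied conditionally on $O$, and by \eqref{E:errors},
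\begin{equation}\label{E:Si}
\sum_i\E\#S_i\le C_\Omega\Big(\theta(h-1)+\frac hT\Big)R^{d-1}.
\end{equation}

We first build a competitor in each cylinder. By \eqref{E:Hi}, the chain $M|_{B_i}+H_i$ has boundary $(Y_0\cap B_i)+(M_0\cap F_i)+S_i+S_i'$, where
\begin{equation*}
S_i'=\big((Y+Y_0)\cap B_i\big)+(M\cap\partial B_i\setminus F_i).
\end{equation*}
Join the points of $S_i'$ vertically to $\overline{F_i}$. With $w$ the signed length for the pair $(M,M_0)$, we get
\begin{equation}\label{E:cell}
\Phi(B_i)\le\|M|_{B_i}\|-\|M_0|_{B_i}\|-w(H_i)+K\#S_i+(K+h)\#S_i'.
\end{equation}
By Lemma \ref{L:cover}(i), an edge of $M$ that meets the bottom of $B_i$ has an endpoint outside $\Ball(0,30dT)$. By Lemma \ref{L:long}, there are at most $C_0$ such edges. The other points of $S_i'$ are counted in \eqref{E:errors}, so
\begin{equation}\label{E:Sprime}
\sum_i\E\#S_i'\le C_\Omega\frac hTR^{d-1}.
\end{equation}

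Next we build a competitor on the torus, namely $M_0+(M+M_0)|_U+\sum_iH_i$. Its length exceeds $L_0(Y_0)$ by at most $\|M|_U\|-\|M_0|_U\|+\sum_iw(H_i)$. By \eqref{E:Hi}, its boundary is $Y_0+S$, where
\begin{equation*}
S=\big((Y+Y_0)\cap U\big)+\Big((M+M_0)\cap\partial U\setminus\bigcup_iF_i\Big)+\sum_iS_i.
\end{equation*}
By the definition of $\Xi_0$,
\begin{equation}\label{E:bulk}
0\le\|M|_U\|-\|M_0|_U\|+\sum_iw(H_i)+K\#S+\Xi_0.
\end{equation}

\textbf{Step 3:} lower bound

Add \eqref{E:bulk} to the sum of the inequalities \eqref{E:cell}. The terms $w(H_i)$ cancel, and $\|M|_P\|\le L(Y)$. Hence
\begin{equation*}
\Psi\le L(Y)+K\#S+K\sum_i\#S_i+(K+h)\sum_i\#S_i'+\Xi_0.
\end{equation*}
The lower bound follows from \eqref{E:errors}, \eqref{E:xi}, \eqref{E:Si}, and \eqref{E:Sprime}.
\end{proof}

\section{Infinite-Volume Surface Tension}\label{S:infinite}

The three subsections below prove Theorem \ref{T:poisson}.

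\subsection{Thermodynamic limit}
Choose $N\to\infty$ along a sequence on which $\beta_N$ converges, and call the limit $\beta$. Choose $K_j\to\infty$, then $h_j$, and then $T_j$, so that $\mathcal E_j=\mathcal E(K_j,h_j,T_j)\to0$. This is possible by Theorem \ref{T:crossing}. Passing to a subsequence of $N$, we may assume that $\sigma_N(K_j,h_j,T_j)$ has a finite limit $\sigma^{(j)}$ for each $j$. None of these choices depends on $\Omega$.

Let $a(R)=R^{1-d}(\E L(Y)-\beta|\Omega|R^d)$. Sending $N\to\infty$ in Proposition \ref{P:compare}, we find, for all large $j$,
\begin{equation*}
\limsup_{R\to\infty}|a(R)-\sigma^{(j)}\Per(\Omega)|\le C_\Omega\mathcal E_j.
\end{equation*}
It follows that $(\sigma^{(j)})$ is a Cauchy sequence. Its limit $\sigma$ does not depend on $\Omega$, and $a(R)\to\sigma\Per(\Omega)$. The leading term identifies $\beta$ with the classical constant.

\subsection{Positivity}
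Let $\Omega^+$ and $\Omega^-$ be unit cubes with a common face, and let $\Omega$ be the box they form. Let $M^\pm$ be the minimal matchings of $Y^\pm=X[R\Omega^\pm]$. By what we have just proved,
\begin{equation}\label{E:merge}
\E L(Y^+)+\E L(Y^-)-\E L(Y)=2\sigma R^{d-1}+o(R^{d-1}).
\end{equation}
The set $Y+Y^++Y^-$ consists of at most two of the three spare points. Apply Proposition \ref{P:parity} with $K=\sqrt R$ and with $\Gamma$ a polygonal line through these three points. This gives $\E L(Y)\le\E L(Y^++Y^-)+O(R^{3/4})$.

On the common face of $R\Omega^\pm$, choose $cR^{d-1}$ sites at distance at least $50$ from each other and from the boundary of the face. Near a site $z$, fix $C_0+2$ points $z_j$ on the face and in $\Ball(z,1/2)$, with mutual distances at least $\rho=\rho(d)\in(0,1)$. With probability at least $c$, the set $X\cap\Ball(z,21)\cap R\Omega^+$ consists of exactly one point in each $\Ball(z_j,\rho/10)$. By Lemma \ref{L:long}, at most $C_0$ of these points are matched outside $\Ball(z,21)$, and at most one is matched to the spare point. So two of them are matched to each other.

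Consequently, there are fixed indices $j\ne l$ such that, with probability at least $c$, an edge of $M^+$ joins $\Ball(z_j,\rho/10)$ to $\Ball(z_l,\rho/10)$. By reflection symmetry and independence, both $M^+$ and $M^-$ have such an edge with probability at least $c^2$. We can then replace these two edges by one edge inside each of the two balls, saving at least $\rho$. Doing so at every site where it is possible gives
\begin{equation*}
\E L(Y^++Y^-)\le\E L(Y^+)+\E L(Y^-)-cR^{d-1}.
\end{equation*}
Comparison with \eqref{E:merge} shows that $\sigma>0$.

\subsection{The torus}
Take $\Omega=(-1/2,1/2)^d$. The cylinders of Lemma \ref{L:cover} can then be chosen parallel to the axes. For such cylinders, Section \ref{S:finite} needs only invariance under translations and the symmetries of the cube. We may therefore take $O$ to be the identity, which leaves $\beta_N$ unchanged, and define $\sigma_N$ using axis-parallel cylinders. Proposition \ref{P:compare} then holds whenever $R_0\le R\le N-4d$.

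Combining it with $a(R)\to2d\sigma$, we obtain
\begin{equation*}
|(\beta_N-\beta)R+2d(\sigma_N-\sigma)|\le C\mathcal E+o(1)\quad\text{as }N\to\infty,
\end{equation*}
both for $R=N/2$ and for $R=3N/4$. Subtracting gives $\limsup_NN|\beta_N-\beta|\le C\mathcal E$. Since $\mathcal E$ can be made arbitrarily small,
\begin{equation*}
\E L_0(Y_0)=\beta_NN^d=\beta N^d+o(N^{d-1}).
\end{equation*}
This completes the proof of Theorem \ref{T:poisson}. \qed

\section{De-Poissonization}\label{S:binomial}

In the plane, the fluctuations of the number of Poisson points are as large as the surface term, so some care is needed. We use a Tauberian argument and the following bound, proved in Appendix \ref{A:parity}.

\begin{prop}\label{P:variance}
For $R\ge1$, $\Var L(X[R\Omega])\le C_\Omega R^d$. The same holds on the torus of side $R$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T:main}]
We treat a domain $\Omega$; the proof on the torus is identical. Put $R=n^{1/d}$. Let $\xi_1,\xi_2,\dots$ be independent and uniform in $R\Omega$. For even $k$, let $f(k)$ and $v(k)$ be the mean and variance of $L(\{\xi_1,\dots,\xi_k\})$. Thus $f(n)=R\,\E L_n$.

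\textbf{Step 1:} increments of $f$

Conditionally on $\#X[R\Omega]=k$, the set $X[R\Omega]$ has the law of $\{\xi_1,\dots,\xi_k\}$. For fixed $A$, large $n$, and even $k$ with $|k-n|\le A\sqrt n$, this event has probability at least $c_An^{-1/2}$. Proposition \ref{P:variance} therefore gives
\begin{equation}\label{E:vsum}
\sum_{|k-n|\le A\sqrt n}v(k)\le C_{A,\Omega}\,n^{3/2},
\end{equation}
where the sum is over even $k$.

Partition $R\Omega$ into $m\le C_\Omega n$ sets $V_i$ of positive volume and diameter at most two, as in Appendix \ref{A:parity}. For $k\ge n/2$, let
\begin{equation*}
\psi(x,y)=\sum_i\frac n{|V_i|}\mathbf 1_{V_i}(x)\mathbf 1_{V_i}(y),\qquad
D=\binom{k+2}2^{-1}\sum_{j<l\le k+2}\psi(\xi_j,\xi_l).
\end{equation*}
The kernel $\psi$ has mean one in each variable separately, and its second moment is $m$. The terms of $D$ are thus uncorrelated, so $\E D=1$ and $\Var D\le C_\Omega/n$.

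Under the measure $D\,d\PP$, the set $\{\xi_1,\dots,\xi_{k+2}\}$ consists of $k$ independent uniform points and a pair at distance at most two. By \eqref{E:chains}, the mean of $L$ under this measure is within two of $f(k)$. By the Cauchy--Schwarz inequality, it is within $(v(k+2)\Var D)^{1/2}$ of $f(k+2)$. Together with \eqref{E:vsum}, this yields
\begin{equation}\label{E:increments}
\sum_{|k-n|\le A\sqrt n}|f(k+2)-f(k)|^2\le C_{A,\Omega}\sqrt n.
\end{equation}

\textbf{Step 2:} convergence of the mean

Define
\begin{equation*}
g_n\Big(\frac{k-n}{\sqrt n}\Big)=R^{1-d}\big(f(k)-\beta Rk^{1-1/d}\big)-\sigma\Per(\Omega)
\end{equation*}
for even $k$, and interpolate linearly. We must show that $g_n(0)\to0$. Since $R^{d-1}\ge\sqrt n$, \eqref{E:increments} shows that the $g_n$ are uniformly H\"older continuous on compact intervals.

Fix $t\in\R$, and put $R_t=(n+t\sqrt n)^{1/d}$, $k_t=\#X[R_t\Omega]$, and $\zeta_{n,t}=(k_t-n)/\sqrt n$. Then $\zeta_{n,t}$ converges in law to $t+\zeta$, with $\zeta$ standard normal. Also,
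\begin{equation*}
f(k_t)=\frac R{R_t}\,\E\big(L(X[R_t\Omega])\mid k_t\big),
\end{equation*}
while $Rk_t^{1-1/d}$ has mean $RR_t^{d-1}+O(1)$ and variance $O(n)$. Theorem \ref{T:poisson} and Proposition \ref{P:variance} now imply
\begin{equation*}
\E g_n(\zeta_{n,t})\to0,\qquad\E g_n(\zeta_{n,t})^2=O(1).
\end{equation*}

The second bound and equicontinuity show that $(g_n)$ is locally bounded. Let $g$ be any locally uniform subsequential limit. By Fatou's lemma and uniform integrability, $\E g(\zeta)^2<\infty$ and $\E g(t+\zeta)=0$ for every $t$. Equivalently, $\E(g(\zeta)e^{t\zeta})=0$ for every $t$. Exponentials span a dense subspace of Gaussian $L^2$, so $g=0$. Hence $g_n(0)\to0$.

\textbf{Step 3:} convergence in $L^2$ for $d\ge3$

By \eqref{E:vsum}, some even $k\in[n,n+n^{1/4}]$ satisfies $v(k)\le C_\Omega n^{5/4}$. Adding $k-n$ points changes $L$ by at most $C_\Omega Rn^{1/4}$. Therefore
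\begin{equation*}
\sqrt{v(n)}\le C_\Omega(n^{5/8}+n^{1/d+1/4})=o(n^{1-1/d})=o(R^{d-1}).
\end{equation*}
Together with Step 2, this proves the theorem.
\end{proof}

\appendix

\section{Parity Estimates}\label{A:parity}

In this appendix, all constants may depend on $\Omega$.

\subsection{Strings and fair bits}
Partition $R\Omega$ into the Voronoi cells of a maximal $1$-separated subset of $R\Omega$. The cells have diameter at most two, and their volumes are bounded below because $\Omega$ is Lipschitz.

Given $\Gamma$ as in Proposition \ref{P:parity}, keep the cells at distance less than two from $\Gamma$. Call two of them adjacent if their distance is less than four. Since $\Gamma$ is connected, this defines a connected graph of bounded degree with at most $Cm$ vertices. Walk around a spanning tree, and split each cell into pieces of equal volume, one for each visit. We obtain a \emph{string} of disjoint sets $V_1,\dots,V_\ell\subseteq R\Omega$ with
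\begin{equation*}
\ell\le Cm,\qquad c\le|V_i|\le C,\qquad\diam(V_i\cup V_{i+1})\le C.
\end{equation*}
Every point within distance $d$ of $\Gamma$ is within $C$ of some $V_i$. If $\Gamma=R\Omega$, the string is a partition of $R\Omega$. The torus can be partitioned in the same way.

The probabilities that $X\cap V_i$ has no point and that it has exactly one point are both bounded below. Hence, for a constant $p>0$, we can sample the sets $X\cap V_i$ independently as follows. With probability $p$, declare $i$ \emph{active}, choose a uniform point $x_i\in V_i$, and let a fair bit decide whether $X\cap V_i$ is $\{x_i\}$ or empty. Otherwise, draw $X\cap V_i$ from the appropriate residual law.

\subsection{Repairing defects}

\begin{proof}[Proof of Proposition \ref{P:parity}]
We condition on $O$ and the spare points throughout. The proof is the same for $\Xi$ and $\Xi_0$.

Let $i_1<\dots<i_\mu$ be the active indices, and put $i_0=0$ and $i_{\mu+1}=\ell+1$. Write
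\begin{equation*}
y_j=x_{i_j},\qquad e_j=i_{j+1}-i_j,\qquad G=\sum_{j=0}^\mu e_j^2.
\end{equation*}
The gaps have geometric tails, so $\E G\le Cm$. Also, $|y_{j+1}-y_j|\le Ce_j$ for $1\le j<\mu$.

\textbf{Step 1:} moving defects to active points

Draw a polygonal line through one point of each $V_i$ in order, using $x_i$ when $i$ is active. Let $S$ be an admissible set with $k$ points. Join each point of $S$ to a vertex of the line within distance $C$, and continue along the line to an active end of the gap containing that vertex. Modulo two, these routes use each segment of the line at most once, and they stay within at most $k$ gaps. Their ends add up to an even set $\tilde S\subseteq\{y_1,\dots,y_\mu\}$ with $\#\tilde S\le k$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E:move}
L(S+\tilde S)\le Ck+C\sqrt{kG}\le\frac K2k+\frac{CG}K\quad\text{if }K\ge C.
\end{equation}
If no index is active, we pair the points of $S$ along the line, and \eqref{E:move} holds with $\tilde S=\emptyset$.

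\textbf{Step 2:} symmetry and concentration

Condition on the parity of the sum of the active bits, and on everything other than these bits. This determines whether the spare point is used. Conditionally, we can write
\begin{equation*}
Y=Y_*+\sum_{j=1}^{\mu-1}\epsilon_j\{y_j,y_{j+1}\},
\end{equation*}
where $Y_*$ is fixed and the $\epsilon_j$ are independent fair bits.

Adding a fixed even set $\tilde S\subseteq\{y_1,\dots,y_\mu\}$ amounts to adding a fixed vector to $\epsilon$, which preserves its law. Thus $D_{\tilde S}=L(Y)-L(Y+\tilde S)$ has conditional mean zero. By \eqref{E:chains}, changing $\epsilon_j$ changes $D_{\tilde S}$ by at most $Ce_j$. Writing $\E'$ for the conditional expectation, the bounded differences inequality gives $\E'e^{\lambda D_{\tilde S}}\le e^{C\lambda^2G}$ for $\lambda>0$. By Jensen's inequality,
\begin{equation*}
\E'\max_{\tilde S}\Big(D_{\tilde S}-\frac K2\#\tilde S\Big)
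\le\frac1\lambda\log\sum_{\tilde S}e^{C\lambda^2G-\lambda K\#\tilde S/2}
\le C\lambda G+\frac\ell\lambda e^{-\lambda K/2}.
\end{equation*}
With $\lambda=K^{-1/2}$, the right-hand side is at most $C(G+\ell)K^{-1/2}$. By \eqref{E:chains} and \eqref{E:move}, $\Xi$ exceeds the maximum on the left by at most $CG/K$. Taking expectations completes the proof.
\end{proof}

\subsection{The variance}

\begin{proof}[Proof of Proposition \ref{P:variance}]
Use a string that partitions the whole region, so that $\ell\le CR^d$. For each $i$, take an independent variable $\omega_i$ that records whether $i$ is active, the point $x_i$, a sample from the residual law, and a fair bit $\pi_i$. Fill the sets $V_i$ in order. If $i$ is inactive, use the residual sample. If $i$ is active, include or omit $x_i$ so that the number of points in $V_1\cup\dots\cup V_i$ has parity $\pi_i$. Given $\omega_1,\dots,\omega_{i-1}$, this decision is fair, so the resulting process is Poisson.

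Now resample $\omega_i$, and let $n_i,n_i'$ be the numbers of points in $V_i$ before and after. If $j$ is the first active index after $i$, then $Y$ changes only in $V_i$ and $V_j$. So $L(Y)$ changes by at most $C(j-i)(n_i+n_i'+1)$. With probability $(1-p)^{\ell-i}$ there is no such $j$, and the change is then at most $CR(n_i+n_i'+1)$.

The variables $n_i,n_i'$ have bounded second moments and are independent of which later indices are active. Resampling the spare point changes $L(Y)$ by at most $CR$. By the Efron--Stein inequality,
\begin{equation*}
\Var L(Y)\le C\sum_{i=1}^\ell\big(1+R^2(1-p)^{\ell-i}\big)+CR^2\le CR^d.\qedhere
\end{equation*}
\end{proof}

\section{Tools from Probability}\label{A:tools}

\subsection{The Mecke formula}
For nonnegative measurable $F$,
\begin{equation*}
\E\sum_{x\in X}F(x,X)=\int_{\R^d}\E F(x,X\cup\{x\})\,dx.
\end{equation*}
Iterating gives the corresponding formula for sums over pairs of distinct points; see \cite{LP}.

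\subsection{Burkholder's inequality}
If $f_0,\dots,f_J$ is a real martingale and $\lambda>0$, then, by \cite{Bu},
\begin{equation*}
\PP\Big(\sum_{j=1}^J(f_j-f_{j-1})^2>\lambda^2\Big)\le\frac{3\,\E|f_J|}\lambda.
\end{equation*}

\subsection{Functions of independent variables}
Let $F$ be a square-integrable function of finitely many independent variables, and let $F^{(j)}$ be its value after the $j$th variable is resampled. The Efron--Stein inequality states that $\Var F\le\frac12\sum_j\E(F-F^{(j)})^2$. If changing the $j$th variable always changes $F$ by at most $c_j$, the bounded differences inequality states that
\begin{equation*}
\E e^{\lambda(F-\E F)}\le\exp\Big(\frac{\lambda^2}8\sum_jc_j^2\Big)\quad\text{for all }\lambda\in\R.
\end{equation*}
Both can be found in \cite{BLM}.

\begin{thebibliography}{99}

\bibitem{AB} G. Alberti and G. Bellettini, \emph{A non-local anisotropic model for phase transitions: asymptotic behaviour of rescaled energies}, European J. Appl. Math. \textbf{9} (1998).

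\bibitem{Al} K. S. Alexander, \emph{Rates of convergence of means for distance-minimizing subadditive Euclidean functionals}, Ann. Appl. Probab. \textbf{4} (1994), 902--922.

\bibitem{BHH} J. Beardwood, J. H. Halton, and J. M. Hammersley, \emph{The shortest path through many points}, Proc. Cambridge Philos. Soc. \textbf{55} (1959), 299--327.

\bibitem{BLM} S. Boucheron, G. Lugosi, and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{BM} J. H. Boutet de Monvel and O. C. Martin, \emph{Mean field and corrections for the Euclidean minimum matching problem}, Phys. Rev. Lett. \textbf{79} (1997).

\bibitem{Bu} D. L. Burkholder, \emph{Distribution function inequalities for martingales}, Ann. Probab. \textbf{1} (1973), 19--42.

\bibitem{KL} Y. Koo and S. Lee, \emph{Rates of convergence of means of Euclidean functionals}, J. Theoret. Probab. \textbf{20} (2007); arXiv:math/0609382.

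\bibitem{KR} K. Krishnan and G. Ray, \emph{Uniqueness and CLT for the ground state of the disordered monomer-dimer model on $\mathbb Z^d$}, arXiv:2406.13089.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{Mo} P. S. Morfe, \emph{Surface tension and $\Gamma$-convergence of Van der Waals-Cahn-Hilliard phase transitions in stationary ergodic media}, arXiv preprint, 2019.

\bibitem{NS92} C. M. Newman and D. L. Stein, \emph{Multiple states and thermodynamic limits in short-ranged Ising spin-glass models}, Phys. Rev. B \textbf{46} (1992).

\bibitem{NS01} C. M. Newman and D. L. Stein, \emph{Are there incongruent ground states in 2D Edwards--Anderson spin glasses?}, Comm. Math. Phys. \textbf{224} (2001).

\bibitem{Pa} C. H. Papadimitriou, \emph{The probabilistic analysis of matching heuristics}, Proc. 15th Allerton Conference on Communication, Control, and Computing, 1978.

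\bibitem{RY} C. Redmond and J. E. Yukich, \emph{Limit theorems and rates of convergence for Euclidean functionals}, Ann. Appl. Probab. \textbf{4} (1994).

\bibitem{Rh93} W. T. Rhee, \emph{A matching problem and subadditive Euclidean functionals}, Ann. Appl. Probab. \textbf{3} (1993), 794--801.

\bibitem{Rh94} W. T. Rhee, \emph{Boundary effects in the traveling salesperson problem}, Oper. Res. Lett. \textbf{16} (1994).

\bibitem{St} J. M. Steele, \emph{Subadditive Euclidean functionals and nonlinear growth in geometric probability}, Ann. Probab. \textbf{9} (1981), 365--376.

\bibitem{Yu} J. E. Yukich, \emph{Probability Theory of Classical Euclidean Optimization Problems}, Lecture Notes in Math. 1675, Springer, 1998.

\end{thebibliography}

\end{document}
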